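\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\e{\mathrm{e}}
\def\gon{\operatorname{gon}}
\def\cg{\operatorname{cov.gon}}
\def\rank{\operatorname{rank}}

\title{A bound for gonality by slopes of normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H51, 14M07; Secondary 14E08, 14H60}
\keywords{gonality, covering gonality, normal bundle, Harder-Narasimhan filtration, double point formula}

\begin{document}

\begin{abstract}
Lazarsfeld's lower bound for the gonality of a smooth complete intersection curve is multiplicative in the degrees of the equations. We show that a multiplicative bound holds for every integral curve $C\subseteq\P^r$. If $\mu_1\le\cdots\le\mu_{r-1}$ are the Harder-Narasimhan slopes of the normal bundle divided by the degree, then $\gon(C)\ge \e^{-1}(\mu_1-1)\mu_2\cdots\mu_{r-1}$, and the constant $\e^{-1}$ is optimal. We deduce a multiplicative bound for the covering gonality of any smooth subvariety with sufficiently positive normal bundle. In small codimension, the double point formula replaces the positivity assumption. In particular, a very general hyperplane section of any smooth variety of codimension two and dimension at least two has covering gonality comparable to its degree.
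\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

All varieties are irreducible and defined over $\mathbb{C}$. The \emph{gonality} $\gon(C)$ of a curve $C$ is the least degree of a dominant rational map $C\dashrightarrow\P^1$. By a classical theorem of Noether, a smooth plane curve of degree $d\ge2$ has gonality $d-1$. Lazarsfeld \cite[Exercise 4.12]{Laz} proved that a smooth complete intersection curve $C\subseteq\P^r$ of type $d_1\le\cdots\le d_{r-1}$ satisfies
\begin{equation}\label{laz}
\gon(C)\ge(d_1-1)d_2\cdots d_{r-1}
\end{equation}
(see also \cite{HLU}). This raises the problem of finding the counterpart of (\ref{laz}) for an arbitrary projective curve. Paoletti \cite{Pa} took up this problem, and he obtained a bound for smooth curves in terms of their Seshadri constants. However, a single long secant line makes the Seshadri constant small. Precise results are known for special classes, such as general arithmetically Cohen-Macaulay space curves \cite{HS}.

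Our first theorem solves the problem by means of the normal bundle. Let $f\colon\widetilde C\to\P^r$ be the normalization of an integral curve $C$ of degree $d$, and let $N_f$ be the quotient of $f^*T_{\P^r}/T_{\widetilde C}$ by its torsion. The \emph{normal slopes}
$$
\mu_1\le\cdots\le\mu_{r-1}
$$
of $C$ are the Harder-Narasimhan slopes of $N_f$, counted with multiplicity and divided by $d$. For a smooth complete intersection, $\mu_i=d_i$. We put $\kappa_r:=(1+1/r)^{-r}$. This sequence decreases to $\e^{-1}=0.367\ldots$.

\begin{theoremalpha}\label{A}
Let $C\subseteq\P^r$, $r\ge2$, be an integral curve with normal slopes $\mu_1\le\cdots\le\mu_{r-1}$.
\begin{enumerate}[$(a)$]
\item $\gon(C)\ge\kappa_r\,(\mu_1-1)\mu_2\cdots\mu_{r-1}$.
\item $\gon(C)>\e^{-2}\mu_1\mu_2\cdots\mu_{r-1}$.
\item Part $(a)$ fails for some curve in $\P^r$ if $\kappa_r$ is replaced by a number larger than $\kappa_{r-1}$. The best constants independent of $r$ in $(a)$ and $(b)$ are $\e^{-1}$ and $\e^{-2}$.
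\end{enumerate}
\end{theoremalpha}

Thus the literal extension of (\ref{laz}) is false, but it fails by at most the factor $\e$. As an example, a smooth curve of degree $d$ and genus $g$ with semistable normal bundle satisfies
$$
\gon(C)>\frac1{\e^{2}}\left(\frac{(r+1)d+2g-2}{(r-1)d}\right)^{r-1}.
$$

\medskip

Next we consider higher dimensions. The \emph{covering gonality} $\cg(X)$ is the least gonality of a curve through a general point of $X$. It is at most the degree of irrationality of $X$, which is at most the degree of any projective embedding. Bastianelli-De Poi-Ein-Lazarsfeld-Ullery \cite{BDELU} showed that a smooth hypersurface of dimension $n$ and degree $d\ge n+2$ has $\cg(X)\ge d-n$. They asked for multiplicative bounds for complete intersections. After partial results by several authors (see the survey \cite{CM}), Chen-Church-Zhao \cite{CCZ} proved
$$
\cg(X)>\big(d_1-2(n+1)\sqrt{d_1}\big)(d_2-n+1)\cdots(d_c-n+1)
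$$
for a general complete intersection of type $(d_1,\ldots,d_c)$ with $d_i\ge n$. We show that multiplicativity is a property of the normal bundle, and needs neither equations nor genericity.

\begin{theoremalpha}\label{B}
Let $V$ be a smooth projective variety with a very ample divisor $H$, and let $X\subseteq V$ be a smooth subvariety of dimension $n\ge1$ and codimension $c\ge1$. Suppose that $N_{X/V}$ is filtered by subbundles so that, for each graded piece $G$, the twist $G\langle-a(G)H\rangle$ is nef for some rational number $a(G)\ge1$. Let $a_1\le\cdots\le a_c$ be the numbers $a(G)$, each repeated $\rank G$ times. Then
$$
\cg(X)\ge\e^{-1}(a_1-n)a_2\cdots a_c.
$$
\end{theoremalpha}

For instance, fix any vector bundle $E$ of rank $c<r$ on $\P^r$. As $k\to\infty$, \emph{every} smooth variety $X$ of codimension $c$ which is the zero scheme of a section of $E(k)$ satisfies
$$
(\e^{-1}-o(1))\deg X\le\cg(X)\le\deg X.
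$$
When $E$ is split and the section is general, \cite{CCZ} gives the better leading constant $1$.

\medskip

Smooth varieties of small codimension are expected to resemble complete intersections \cite{H2}. In codimension two, those of fixed dimension $n\ge2$ and large degree are of general type, by Ellingsrud-Peskine \cite{EP}, Braun-Ottaviani-Schneider-Schreyer \cite{BOSS}, and Schneider \cite{Sch}. These theorems rest on the double point formula $c_2(N)=dH^2$ for the normal bundle $N$. The same formula gives a gonality bound of optimal order in $d$, with no hypothesis on $N$.

\begin{theoremalpha}\label{C}
Let $X\subseteq\P^{n+2}$ be a smooth projective variety of dimension $n\ge2$ and degree $d$, and let $Y$ be a very general hyperplane section of $X$. Then
$$
\frac{d}{2\e\, n^2(n+1)^2}\le\cg(Y)\le d.
$$
\end{theoremalpha}

In higher codimension, we bound the degree of the fibers of rational maps.

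\begin{theoremalpha}\label{D}
For every $n$ there is a constant $\epsilon_n>0$ with the following property. Let $X\subseteq\P^r$ be a smooth projective variety of dimension $n$, codimension $c\ge1$, and degree $d$. If $1\le j\le n-c+1$, then the general fiber of any dominant rational map $X\dashrightarrow\P^j$ has degree at least $\epsilon_nd$.
\end{theoremalpha}

Some restriction on $c$ is necessary. Indeed, the $k$-th Veronese embedding of $\P^n$, projected to $\P^{2n+1}$, has degree $k^n$ and carries a pencil of degree $k^{n-1}$.

We have not been able to prove the bound of Theorem \ref{C} for $X$ itself. Our results also do not settle the conjecture that smooth $n$-folds of large degree in $\P^{2n}$ are of general type (see \cite{AT}).

\medskip

The proofs in \cite{Laz} and \cite{Pa} use Bogomolov instability. We instead place a curve with a pencil in $\P^r\times\P^1$, and count sections along its infinitesimal neighborhoods. Such counts go back to Hartshorne's work on formal functions \cite{H1} (see also \cite{Ot}). What matters here is their exact leading term. The proof of Theorem \ref{C} also uses differentiation in the parameter direction, a technique of Ein-K\"uchle-Lazarsfeld \cite{EKL}.

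Section \ref{sec-pre} gathers facts on slopes, covering families, and nef divisors. Theorems \ref{A} and \ref{B} are proved in Section \ref{sec-curves}, Theorem \ref{C} in Section \ref{sec-two}, and Theorem \ref{D} in Section \ref{sec-small}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec-pre}

Our general references are \cite{PAG} for positivity and \cite{HL} for semistability.

\subsection{Slopes}
Let $C$ be a smooth projective curve with a divisor $H$ of degree $\delta>0$. Below, $H$ will always be the pullback of the hyperplane class. Let $E$ be a vector bundle of rank $p$ on $C$. The \emph{slopes} of $E$ are the slopes of the graded pieces of its Harder-Narasimhan filtration, each repeated according to the rank. Dividing them by $\delta$, we get the \emph{normalized slopes}. Their product is denoted by $\Pi(E)$.

For $y\in\mathbb{R}^p$, let $P_y(k)$ be the sum of the $k$ smallest entries of $y$. We write $E\succeq y$ if every quotient bundle $Q$ of $E$ satisfies
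$$
\deg Q\ge\delta\, P_y(\rank Q).
$$
Let $x$ be the sequence of normalized slopes of $E$. Then $E\succeq x$, with equality for the Harder-Narasimhan quotients. The function $P_x$ is linear between the ranks of these quotients, and $P_y$ is convex. Hence $E\succeq y$ if and only if $P_x\ge P_y$. The symbol $a^{[q]}$ stands for $q$ entries equal to $a$.

\begin{lemma}\label{slopes}
Let $E,E',E''$ be vector bundles on $C$.
\begin{enumerate}[$(1)$]
\item If $0\to E'\to E\to E''\to0$ is exact, $E'\succeq y'$, and $E''\succeq y''$, then $E\succeq(y',y'')$.
\item Let $E'\to E$ be generically surjective. If $E'\succeq(a,\ldots,a)$, then $E\succeq(a,\ldots,a)$. If the ranks are equal and $E'\succeq y$, then $E\succeq y$.
\item If $E\succeq y$ and all $y_i$ are positive, then $\Pi(E)\ge\prod y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be a quotient bundle of $E$, and let $Q'\subseteq Q$ be the image of $E'$. In (1), $Q/Q'$ is a quotient of $E''$, and removing its torsion does not increase its degree. In (2), $Q'$ has the same rank as $Q$, so $\deg Q\ge\deg Q'$. This gives (1) and (2).

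For (3), arrange $x$ and $y$ in increasing order. Then $x_1\ge y_1>0$, and the partial sums of $x_i-y_i$ are non-negative. By concavity of the logarithm and summation by parts,
$$
\sum(\log x_i-\log y_i)\ge\sum\frac{x_i-y_i}{x_i}\ge0. \qedhere
$$
\end{proof}

\begin{lemma}\label{product}
Let $1\le a_1\le\cdots\le a_p$. If $E\succeq(1^{[q+p]})$ and $E\succeq(0^{[q]},a_1,\ldots,a_p)$, then
$$
\Pi(E)\ge(a_1-q)a_2\cdots a_p\quad\text{and}\quad\Pi(E)\ge\Big(1+\frac qp\Big)^{-p}a_1\cdots a_p.
$$
\end{lemma}

\begin{proof}
The hypotheses say that $P_x(k)\ge k$ and $P_x(q+l)\ge a_1+\cdots+a_l$. For the first inequality, we may assume that $a_1>q$. Then $E\succeq(1^{[q]},a_1-q,a_2,\ldots,a_p)$, and Lemma \ref{slopes} (3) applies.

For the second, define $w_l:=\min\{a_l-1,\ q-w_1-\cdots-w_{l-1}\}$ inductively. For each $l$, either $w_1+\cdots+w_l=q$, or $a_i-w_i=1$ for all $i\le l$. It follows that
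$$
E\succeq(1^{[q]},a_1-w_1,\ldots,a_p-w_p).
$$
Since $0\le w_i\le a_i-1$, we have $a_i-w_i\ge a_i/(1+w_i)$. Finally, $\prod(1+w_i)\le(1+q/p)^p$ because $\sum w_i\le q$.
\end{proof}

\subsection{Normal bundles and covering families}\label{covering}
Let $f\colon C\to V$ be a non-constant morphism from a smooth projective curve to a smooth variety. We define $N_f$ to be the quotient of $f^*T_V/T_C$ by its torsion, so $N_f^*$ is a subbundle of $f^*\Omega_V$. If $f$ factors through a morphism $f'\colon C\to X$ to a smooth subvariety $X\subseteq V$, then there is an exact sequence
\begin{equation}\label{normalseq}
0\longrightarrow N_{f'}\longrightarrow N_f\longrightarrow f'^*N_{X/V}\longrightarrow0.
\end{equation}

A \emph{covering family} on a smooth projective variety $X$ is a smooth projective family of curves $\mathcal C\to B$ with a dominant morphism $\mathcal C\to X$, which maps a general fiber birationally onto its image. The covering gonality is attained by the general fiber of such a family (see \cite[Section 1]{BDELU}). If $f'\colon C\to X$ is the fiber over a general point $b\in B$, then $T_bB\otimes\O_C\to N_{f'}$ is generically surjective by generic smoothness. Therefore
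\begin{equation}\label{moving}
N_{f'}\succeq(0^{[\dim X-1]}).
\end{equation}

Now let $X\subseteq\P^r$ be smooth of codimension $c$ and degree $d$, with normal bundle $N$. As a quotient of $T_{\P^r}(-1)|_X$, the bundle $N(-1)$ is globally generated. We use the double point formula for an embedding in the form of the self-intersection formula \cite[Corollary 6.3]{Fu}:
\begin{equation}\label{dpf}
c_c(N)=dH^c.
\end{equation}

\subsection{Inequalities for nef divisors}
Let $D$ and $D'$ be nef $\mathbb{Q}$-divisors on a projective variety of dimension $m$. The \emph{Khovanskii-Teissier inequalities} state that the sequence $D^i\cdot D'^{\,m-i}$ is log-concave \cite[Example 1.6.4]{PAG}. \emph{Siu's criterion} states that $D-D'$ is big if $D^m>m\,D^{m-1}\cdot D'$ \cite[Theorem 2.2.15]{PAG}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A multiplicative gonality bound for curves}\label{sec-curves}

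Here we prove Theorems \ref{A} and \ref{B}. Both come from the following inequality, which is an equality when the curve is a smooth complete intersection of multiples of $D$.

\begin{proposition}\label{volume}
Let $V$ be a smooth projective variety of dimension $m\ge2$, and let $f\colon C\to V$ be a morphism from a smooth projective curve which is birational onto its image. Suppose that the slopes $\nu_1,\ldots,\nu_{m-1}$ of $N_f$ are positive. Then every ample $\mathbb{Q}$-divisor $D$ on $V$ satisfies
$$
D^m\,\nu_1\cdots\nu_{m-1}\le(D\cdot C)^m.
$$
\end{proposition}

\begin{proof}
By homogeneity, we may assume that $D$ is integral. Put $L:=\O_V(kD)$, and filter $H^0(V,L)$ by the order of vanishing at the generic point of $f(C)$.

If a section has order at least $a$ there, then it has order at least $a$ at every point of $f(C)$. Its $a$-th jet is therefore a section of $f^*(S^a\Omega_V\otimes L)$. This jet lies in the subbundle $S^aN_f^*\otimes f^*L$ over the open set where $f$ is an embedding, and hence over all of $C$. It vanishes exactly when the order exceeds $a$. Thus
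$$
h^0(V,L)\le\sum_{a\ge0}h^0(C,S^aN_f^*\otimes f^*L).
$$

In characteristic zero, symmetric powers and tensor products of semistable bundles on a curve are semistable \cite[Corollary 6.4.14]{PAG}. So $S^aN_f^*\otimes f^*L$ has a filtration with semistable graded pieces. Their slopes, repeated according to the rank, are the numbers
$$
k(D\cdot C)-\alpha\cdot\nu,\qquad\alpha\in\mathbb{Z}_{\ge0}^{m-1},\quad|\alpha|=a.
$$
A semistable bundle of rank $p$ and slope $\lambda$ has no section if $\lambda<0$. If $\lambda\ge0$, it has at most $p(\lambda+1)$ independent sections, as one sees by twisting down by $\lfloor\lambda\rfloor+1$ points. Consequently,
$$
h^0(V,L)\le\sum_{\alpha\cdot\nu\le k(D\cdot C)}\big(k(D\cdot C)-\alpha\cdot\nu+1\big)
=\frac{k^m(D\cdot C)^m}{m!\,\nu_1\cdots\nu_{m-1}}+O(k^{m-1}).
$$
The left hand side is $k^mD^m/m!+O(k^{m-1})$, and we let $k\to\infty$.
\end{proof}

We apply this to the graph of a pencil.

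\begin{proposition}\label{main}
Let $f\colon C\to\P^r$ be a morphism from a smooth projective curve which is birational onto its image. Write $r=n+c$ with $n,c\ge1$, and suppose that $N_f\succeq(0^{[n-1]},a_1,\ldots,a_c)$, where $1\le a_1\le\cdots\le a_c$. Then
$$
\gon(C)\ge\kappa_r(a_1-n)a_2\cdots a_c\quad\text{and}\quad
\gon(C)\ge\kappa_r\Big(1+\frac nc\Big)^{-c}a_1\cdots a_c.
$$
\end{proposition}

\begin{proof}
Let $\varphi\colon C\to\P^1$ have degree $b=\gon(C)$, and put
$$
g:=(f,\varphi)\colon C\longrightarrow\P^r\times\P^1.
$$
The bundle $N_g$ has rank $r$. Since $d\varphi\ne0$, the map $f^*T_{\P^r}\to N_g$ is generically an isomorphism. As $T_{\P^r}(-1)$ is globally generated, we get $N_g\succeq(1^{[r]})$.

The first projection induces a surjection $N_g\to N_f$. Its kernel is a line bundle which receives a non-zero map from $\varphi^*T_{\P^1}$, so it has positive degree. Hence $N_g\succeq(0^{[n]},a_1,\ldots,a_c)$. By Lemma \ref{product}, it now suffices to show that $b\ge\kappa_r\Pi(N_g)$.

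Let $H$ and $F$ be the pullbacks of the hyperplane classes of the two factors. Put $\delta:=H\cdot C$ and
$$
D:=H+\frac{\delta}{rb}F.
$$
Then $D^{r+1}=(1+1/r)\delta/b$ and $D\cdot C=(1+1/r)\delta$. Proposition \ref{volume} gives
$$
\Big(1+\frac1r\Big)\frac\delta b\cdot\delta^r\,\Pi(N_g)\le\Big(1+\frac1r\Big)^{r+1}\delta^{r+1},
$$
which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have $\mu_1\ge1$, because $N_f$ is a quotient of $f^*T_{\P^r}$. So $(a)$ and $(b)$ follow from the case $n=1$ of Proposition \ref{main}.

For $(c)$, let $V$ be the blow-up of $\P^r$ along a linear subspace of codimension two, and let $F$ be a fiber of $V\to\P^1$. Then $H^r=H^{r-1}\cdot F=1$ and $F^2=0$. For positive integers $k$ and $t$, let $C$ be the intersection of $r-1$ general members of the very ample system $|k(H+tF)|$. It maps birationally to its image in $\P^r$, and
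$$
\gon(C)\le F\cdot C=k^{r-1},\qquad H\cdot C=k^{r-1}(1+(r-1)t).
$$
The bundle $N_{C/V}=\O_C(k(H+tF))^{\oplus(r-1)}$ maps generically isomorphically to $N_f$. By Lemma \ref{slopes} (2), every normal slope is at least $k(1+rt)/(1+(r-1)t)$. Hence
$$
\limsup_{k,t\to\infty}\frac{\gon(C)}{(\mu_1-1)\mu_2\cdots\mu_{r-1}}\le\Big(\frac{r-1}r\Big)^{r-1}=\kappa_{r-1}.
$$
Since $\kappa_{r-1}\to\e^{-1}$, this proves the statements about $(a)$.

Finally, the rational normal curve in $\P^r$ has gonality one and normal bundle $\O_{\P^1}(r+2)^{\oplus(r-1)}$. The product of its normal slopes is $(1+2/r)^{r-1}$, which tends to $\e^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $f\colon C\to X\subseteq V$ be a general member of a covering family on $X$. The hypothesis and Lemma \ref{slopes} (1) give $f^*N_{X/V}\succeq(a_1,\ldots,a_c)$. By (\ref{normalseq}) and (\ref{moving}), the normal bundle of $f$ in $V$ satisfies
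$$
N_f\succeq(0^{[n-1]},a_1,\ldots,a_c).
$$
Embed $V$ by $|H|$, and let $\pi\colon V\to\P^{n+c}$ be a general linear projection. It is \'etale at the generic point of $f(C)$, and it maps $f(C)$ birationally onto its image. Thus $N_f\to N_{\pi\circ f}$ is generically an isomorphism. We conclude by Lemma \ref{slopes} (2) and Proposition \ref{main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A covering gonality bound in codimension two}\label{sec-two}

To prove Theorem \ref{C}, we must control the normal bundle on an arbitrary covering family of curves, to which the usual restriction theorems do not apply. The hyperplane section enters through the next lemma.

\begin{lemma}\label{big}
Let $Z$ be a projective variety of dimension $m$ with a morphism $Z\to\P^r$ whose image has dimension at least two. Let $Z_\Lambda$ be the inverse image of a general hyperplane $\Lambda$. Suppose that $\Theta$ is an ample $\mathbb{Q}$-divisor on $Z$ with $\Theta^m\ge\theta^2\,\Theta^{m-2}\cdot H^2$ for some $\theta>0$. Then $\Theta-tH$ is big on $Z_\Lambda$ for all rational $0<t<\theta/(m-1)$.
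\end{lemma}

\begin{proof}
By Bertini's theorem, $Z_\Lambda$ is a variety. The Khovanskii-Teissier inequalities give
$$
(\Theta^{m-1}\cdot H)^2\ge\Theta^m\,(\Theta^{m-2}\cdot H^2)\ge\theta^2(\Theta^{m-2}\cdot H^2)^2.
$$
Since $\Theta^{m-2}\cdot H^2>0$, Siu's criterion applies on $Z_\Lambda$.
\end{proof}

For the remainder of this section, $X\subseteq\P^r$ is as in Theorem \ref{C}, so $r=n+2$, and $N$ is its normal bundle. Consider the incidence variety
$$
I:=\{(x,\Lambda)\in X\times\check\P^r\mid x\in\Lambda\},
$$
which is a projective bundle over $X$.

\begin{proposition}\label{two}
Let $\mathcal C\to B$ be a smooth projective family of curves over a variety, and let $\mathcal C\to I$ be a dominant morphism. Suppose that each fiber maps to a point in $\check\P^r$ and to a curve in $X$. If $a_1\le a_2$ are the normalized slopes of the pullback of $N$ to a general fiber $C$, then
$$
a_1a_2\ge\frac d{8n^2}.
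$$
\end{proposition}

\begin{proof}
Put $A:=c_1(N)$ and $\delta:=H\cdot C$. Since $N(-1)$ is globally generated, $N$ is ample and $a_1\ge1$.

Suppose first that $a_1=a_2$. The Segre class $A^2-c_2(N)$ of the globally generated bundle $N$ is effective, so (\ref{dpf}) gives $A^n\ge d\,A^{n-2}\cdot H^2$. The curves of the family cover a dense subset of a general hyperplane section, so a big divisor on that section has non-negative degree on them. Lemma \ref{big} with $Z=X$ yields $2a_1\ge\sqrt d/(n-1)$, which suffices.

Now suppose that $a_1<a_2$. After shrinking $B$, the destabilizing quotient line bundles fit into a family \cite[Theorem 2.3.2]{HL}. They define a morphism from $\mathcal C$ to the bundle $\P(N)$ of one-dimensional quotients. Let $Z\subseteq\P(N)$ be the closure of its image, and put $J:=Z\times_XI$. Then $Z$ dominates $X$, and $J$ is a projective bundle over $Z$. The fiber of $J$ over $\Lambda\in\check\P^r$ is $Z_\Lambda$, and we have a morphism $\mathcal C\to J$.

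The tautological class $\zeta$ of $\P(N)$ satisfies $\zeta\cdot C=a_1\delta$. By (\ref{dpf}), it also satisfies $A\zeta=\zeta^2+dH^2$. For rational $\sigma>0$, the divisor $\Theta:=\sigma^{-1}A+\sigma\zeta$ is ample, and
$$
\Theta^2-2dH^2=\sigma^{-2}A^2+(\sigma^2+2)\zeta^2.
$$
So Lemma \ref{big} applies to $Z$ with $\theta=\sqrt{2d}$. As $\dim Z\le n+1$, the divisor $\Theta-tH$ is big on a general $Z_\Lambda$ for every rational $0<t<\sqrt{2d}/n$. We claim that
\begin{equation}\label{claim}
(\Theta-tH+\sigma H)\cdot C\ge0.
\end{equation}

\smallskip
\noindent\emph{Case 1: $\dim Z=n$.} Then $\dim J=\dim I$, so $\mathcal C\to J$ is dominant. The curves therefore cover a dense subset of a general $Z_\Lambda$, and $(\Theta-tH)\cdot C\ge0$.

\smallskip
\noindent\emph{Case 2: $Z=\P(N)$.} Choose $m>0$ so that $L:=\O_Z(m(\Theta-tH))$ is a line bundle with a non-zero section on the generic fiber of $J\to\check\P^r$. For some $m'\ge0$, there is then a non-zero section
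$$
s\in H^0\big(J,L\boxtimes\O_{\check\P^r}(m')\big)=H^0(Z,L\otimes S^{m'}K^*).
$$
Here $K$ is the pullback of $\Omega_{\P^r}(1)$, whose fiber at $x$ is the space of linear forms vanishing at $x$. Let $W\subseteq J$ be the closure of the image of $\mathcal C$, let $\ell$ be the multiplicity of $s$ along $W$, and let $w=(z,\Lambda)$ be a general point of $W$.

Since $W$ dominates $I$, the section $s$ does not vanish identically on the fiber of $J\to I$ through $w$. This fiber is a line on which $L$ has degree $m\sigma$. Hence $\ell\le m\sigma$.

Since $W$ also dominates $Z$, the morphism $W\to Z$ is smooth at $w$. So the fiber $J_z$ of $J\to Z$ is transverse to $W$ at $w$. The leading term of $s$ at $w$ is a non-zero form of degree $\ell$ on the normal space of $W$, and it follows that $s|_{J_z}$ has multiplicity exactly $\ell$ at $w$. Now $s|_{J_z}$ is a homogeneous polynomial on the vector space $K_z$. Thus it has an $\ell$-th derivative, in suitable directions $v_1,\ldots,v_\ell\in K_z$, which is non-zero at $w$.

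The bundle $\Omega_{\P^r}(2)$ is globally generated, so up to scalars the $v_i$ are values of global sections of $K(H)$. Contracting $s$ with these sections, we obtain a section of
$$
L(\ell H)\boxtimes\O_{\check\P^r}(m'-\ell)
$$
which does not vanish at $w$. It is therefore non-zero on a general curve $C$ of the family. Since $C$ is contracted in $\check\P^r$, we get $(m(\Theta-tH)+\ell H)\cdot C\ge0$. Together with $\ell\le m\sigma$, this proves (\ref{claim}).

\smallskip
Divide (\ref{claim}) by $\delta$, and let $t$ tend to $\sqrt{2d}/n$. For all rational $\sigma>0$, we find
$$
\sigma^{-1}(a_1+a_2)+\sigma(a_1+1)\ge\frac{\sqrt{2d}}n.
$$
Taking the infimum over $\sigma$ gives $(a_1+a_2)(a_1+1)\ge d/(2n^2)$. The left hand side is at most $4a_1a_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The upper bound comes from a linear projection.

For the lower bound, consider triples consisting of a smooth projective curve $C$, a map $C\to\P^1$ of positive degree less than $d/(2\e\, n^2(n+1)^2)$, and a morphism from $C$ to a fiber of $I\to\check\P^r$ which is birational onto its image. These triples form countably many irreducible families. If none of these families dominates $I$, then no such curve passes through a very general point of a very general hyperplane section, and the theorem holds.

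Suppose that one family dominates $I$. Let $C\to Y=X\cap\Lambda$ be its general member, and let $f\colon C\to\Lambda=\P^{n+1}$ be the induced map. Then $Y$ is smooth, $N_{Y/\Lambda}=N|_Y$, and $C$ is a general member of a covering family on $Y$. By (\ref{normalseq}) and (\ref{moving}), we have $N_f\succeq(0^{[n-2]},a_1,a_2)$, with $a_1,a_2$ as in Proposition \ref{two}. Propositions \ref{main} and \ref{two} give
$$
\gon(C)\ge\frac1\e\Big(\frac2{n+1}\Big)^2a_1a_2\ge\frac d{2\e\, n^2(n+1)^2},
$$
which is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A degree bound for fibers in small codimension}\label{sec-small}

We finish with Theorem \ref{D}. To use (\ref{dpf}) in any codimension, we first bound a top Chern class by a product of slopes.

\begin{lemma}\label{chern}
Let $D$ be an ample $\mathbb{Q}$-divisor on a normal projective variety of dimension $n$, and let $N$ be a globally generated vector bundle of rank $c\le n$. Let $\beta_1D^n,\ldots,\beta_cD^n$ be the Harder-Narasimhan slopes of $N$ with respect to $D$, counted with multiplicity. Then
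$$
c_c(N)\cdot D^{n-c}\le(2cn)^c\,\beta_1\cdots\beta_c\,D^n.
$$
\end{lemma}

\begin{proof}
Let $N=Q_0\to Q_1\to\cdots\to Q_q=0$ be the Harder-Narasimhan quotients. We pass to a resolution on which they become locally free modulo torsion, and keep the same notation. This does not change the numbers $c_1(Q_l)\cdot D^{n-1}$. Write $p_l$ for the rank and $\gamma_lD^n$ for the slope of $G_l:=\ker(Q_{l-1}\to Q_l)$, so that $\gamma_1>\cdots>\gamma_q\ge0$. We have
$$
c_c(N)=\prod_lc_{p_l}(G_l),\qquad c_{p_l}(G_l)=\sum_i(-1)^ic_{p_l-i}(Q_{l-1})\,s_i(Q_l),
$$
where $\sum(-1)^is_i(Q)$ is the inverse of the total Chern class of $Q$.

If $Q$ is globally generated, then the classes $c_i$, $s_i$, $c_1^i-c_i$, and $c_1^i-s_i$ of $Q$ are pullbacks of non-negative combinations of Schubert classes. By Kleiman's transversality theorem, any top-degree product of such classes and nef divisors is non-negative. With $B_l:=c_1(Q_{l-1})+c_1(Q_l)$, we therefore obtain
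$$
c_c(N)\cdot D^{n-c}\le B_1^{p_1}\cdots B_q^{p_q}\cdot D^{n-c}.
$$
Each $B_l$ is nef, and $B_l\cdot D^{n-1}\le2c\gamma_lD^n$. By Siu's criterion, $2cn\gamma_lD-B_l$ is pseudoeffective. We may thus replace the factors $B_l$ by $2cn\gamma_lD$, one at a time, without decreasing the product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $X'$ be the normalization of the graph of the given map in $\P^r\times\P^j$. Let $H$ and $L$ be the pullbacks of the two hyperplane classes, and let $N$ be the pullback of the normal bundle of $X$. The numbers $u_i:=L^i\cdot H^{n-i}$ on $X'$ are positive for $i\le j$ and zero for $i>j$. The degree of a general fiber is $b:=u_j$.

Put $t:=u_{j-1}/u_j$ and $D:=H+tL$, which is ample. By log-concavity, $t^iu_i\le t^jb$ for all $i$, with equality for $i=j-1$. Since $j-1\le n-c$, expanding the powers of $D$ on $X'$ gives
\begin{equation}\label{sizes}
D^n\le2^nt^jb,\qquad H^c\cdot D^{n-c}\ge t^jb,\qquad h:=\frac{H\cdot D^{n-1}}{D^n}\ge2^{-n}.
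\end{equation}

For $k$ large and divisible, let $C\subseteq X'$ be the intersection of $n-1$ general members of $|kD|$. It is a smooth curve in the smooth locus, and $g\colon C\to\P^r\times\P^j$ is birational onto its image. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, the Harder-Narasimhan filtration of $N$ restricts to that of $N|_C$. Let $\beta_1,\ldots,\beta_c$ be as in Lemma \ref{chern}. The normalized slopes of $N|_C$ are then the numbers $\beta_i/h$, and those of $N_{C/X'}$ are all equal to $k/h$. All of these are at least one.

There is a natural surjection $N_g\to N|_C$. The bundle $N_{C/X'}\oplus T_{\P^j}|_C$ maps generically isomorphically to its kernel, so
$$
N_g\succeq\big(0^{[j]},\beta_1/h,\ldots,\beta_c/h,(k/h)^{[n-1]}\big).
$$
Since $X'\to\P^j$ is dominant, the map $N_{C/X'}\oplus T_{\P^r}|_C\to N_g$ is generically surjective. So we also have $N_g\succeq(1,\ldots,1)$. Lemma \ref{product} yields
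$$
\Pi(N_g)\ge\e^{-j}k^{n-1}h^{-(r-1)}\beta_1\cdots\beta_c.
$$

We now apply Proposition \ref{volume} on $\P^r\times\P^j$, where the top self-intersection of $D$ is at least $t^j$. As $H\cdot C=h\,(D\cdot C)$ and $D\cdot C=k^{n-1}D^n$, we get $t^jh^{r+j-1}\Pi(N_g)\le k^{n-1}D^n$. Hence
$$
\beta_1\cdots\beta_c\le\e^jh^{-j}t^{-j}D^n.
$$
Combining this with (\ref{dpf}), Lemma \ref{chern}, and (\ref{sizes}), we find
$$
d\,t^jb\le c_c(N)\cdot D^{n-c}\le(2cn)^c\e^jh^{-j}t^{-j}(D^n)^2\le(2cn)^c\e^j2^{n(j+2)}t^jb^2.
$$
Since $c,j\le n$, the theorem holds with $\epsilon_n=(2^{n+3}\e\, n^2)^{-n}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
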